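# Tight Maps and Integral Gromov-Witten Invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct motivic Gromov-Witten classes with integer coefficients for smooth projective varieties, in every genus and every characteristic, and determine the subrings of $\mathbb Q$ over which the axioms can be satisfied.

## 0. Introduction

Let $V$ be a smooth projective variety over a field $k$. Behrend and Manin [BM, Theorems 7.5 and 9.2] realized the invariants axiomatized in [KM] as correspondences
$$GW_{g,n,\beta}\in A^*(\overline M_{g,n}\times V^n)\otimes\mathbb Q .$$
They assumed that $g=0$, that $V$ is convex, and that $\beta$ is bounded by the characteristic. The first two hypotheses were removed by Behrend [B] and Li and Tian [LT], and the third by Poma [P], using [AO]. The rational coefficients remain. They come from automorphism groups of multiple covers, which in characteristic $p$ may be wild or non-reduced. We determine which denominators can be avoided.

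Call $\beta$ *simple* if it leaves no room for a double cover of a rational curve. By a *Gromov-Witten system* over $\Lambda\subset\mathbb Q$ we mean a collection of classes with coefficients in $\Lambda$ which satisfies the axioms, except those about forgetting tails, and lifts $GW$ in simple classes (Definition 4.1). Over every field $k$, and with no bound on the degree, we prove the following.

1. Every $V$ has classes over $\mathbb Z$ in all genera, which split with respect to a deformation of the diagonal (Theorem 6.3). At tree level, with one marked point distinguished as a root, the deformation can be removed over $\mathbb Z$ (Theorem 7.1).
2. Gromov-Witten systems over $\Lambda$ exist for all $V$ **if and only if** $\frac12\in\Lambda$ (Theorems 7.1 and 8.1).
3. Systems which also satisfy the axioms about forgetting tails exist for all $V$ **if and only if** $\Lambda=\mathbb Q$ (Theorem 8.1).
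4. For convex $V$, the tree-level system of [BM] lifts to $\mathbb Z$ with all of its axioms (Theorem 7.1).

The identities hold in the Chow groups themselves, torsion included. There are three steps in the construction.

A. Compactify the space of maps $C\to V$ by *tight maps*. The bubbles are now possibly non-reduced curves of arithmetic genus zero, subject to a minimality condition which excludes automorphisms. The result is a proper algebraic space with a virtual class.

B. Measure the failure of splitting. The $m$-fold iterated defect vanishes in degrees less than $m$. By repeatedly inserting rational curves at a node, we sum the defect to a universal correspondence $K$.

C. Remove $K$ by a sum over graphs. This requires a square root, and so the inversion of $2$.

Integral invariants have been studied mainly in symplectic geometry. Ruan and Tian [RT] treated semi-positive manifolds. Following Fukaya and Ono [FO] and B. Parker, Bai and Xu [BX1] defined integer-valued invariants of all compact symplectic manifolds, and in [BX2] an associative product over $\mathbb Z$. They point out that splitting requires a deformed pairing (see also [N]), as in quantum $K$-theory [G1], [AMS], and that the axioms about forgetting points may fail. Theorem 8.1 shows that no other construction can escape these two phenomena. We know of no earlier integral theory for general $V$ in positive characteristic.

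Tight maps are related to Hønsen's Cohen-Macaulay curves [H], and our minimality condition is modelled on Bridgeland's perverse quotients [Br]. Step B uses MacPherson's graph construction [F, §18.1]. Step C is an integral form of Givental's group action [G2].

Part I carries out Step A. Part II contains Steps B and C and the counterexamples.

The reader should note that in non-simple classes our correspondences differ in general from $GW$, as they must by Theorem 8.1. We do not give a formula for the difference, and we do not compare them with the invariants of [BX1].

**Conventions.** The variety $V$ has pure dimension and a fixed very ample sheaf $\mathcal O_V(1)$. As in [BM], $H_2(V)^+$ is the semigroup of homomorphisms $\operatorname{Pic}V\to\mathbb Z$ which are non-negative on ample sheaves. The *degree* of $\beta$ is $|\beta|=\beta(\mathcal O_V(1))$. There are finitely many classes of each degree, and series in the symbols $q^\beta$ are completed with respect to degree. Chow groups have integer coefficients. For algebraic spaces and quotient stacks they are those of [EG].

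# Part I. Spaces of Tight Maps

## 1. Modifications

Let $\mathfrak M$ be the smooth algebraic $k$-stack of pairs $(C,P)$. Here $C\to T$ is a flat proper family of nodal curves, not necessarily connected, and $P\subset C$ is a closed subspace, étale over $T$ and contained in the smooth locus.

By a *family* we mean such a pair over a smooth quasi-projective $k$-scheme $B$, with $C$ projective over $B$. It is *versal* if $B\to\mathfrak M$ is smooth. We usually omit $P$ from the notation.

**Definition 1.1.** A *modification* of $(C,P)$ over $T$ consists of

1. a flat, proper, finitely presented algebraic space $\Gamma\to T$ with fibers of dimension at most one,
2. a $T$-morphism $p:\Gamma\to C$ such that $\mathcal O_C\to Rp_*\mathcal O_\Gamma$ is an isomorphism,
3. a lift $y:P\to\Gamma$ of the inclusion $P\subset C$.

Condition (2) is open and may be checked on fibers. A *center* is a point of $C$ over which $p$ has a one-dimensional fiber. Away from the centers $p$ is finite, hence an isomorphism. The geometric fibers of $\Gamma\to T$ have no embedded points, since these would give torsion in $p_*\mathcal O_\Gamma$.

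The stack of all curves and the spaces of morphisms between curves are algebraic [St, Tags 0D5A, 0D1C]. So modifications form an algebraic stack $\mathfrak R$, locally of finite type over $\mathfrak M$. The trivial modifications $\Gamma=C$ form an open substack isomorphic to $\mathfrak M$. Let $\mathfrak H\subset\mathfrak R$ be its scheme-theoretic closure. For a family $C$, write $\mathfrak R(C)$ and $\mathfrak H(C)$ for the pullbacks to $B$.

**Proposition 1.2.**

1. *The morphism $\mathfrak H\to\mathfrak M$ is flat of relative dimension zero.*
2. *We have $\mathfrak H(C_1\amalg C_2)=\mathfrak H(C_1)\times_B\mathfrak H(C_2)$.*
3. *Let $C$ be obtained from $C'$ by gluing two marked sections $x',x''$ to a node $x$. Gluing identifies the open part of $\mathfrak H(C')$ where $x',x''$ are not centers with the open part of $\mathfrak H(C)$ where $x$ is not a center.*

*Proof.* We may assume that $k$ is algebraically closed. Let $C$ be versal, so that $\mathfrak H(C)$ is the closure of $B$ in $\mathfrak R(C)$. Fix a modification of a closed fiber $C_b$, with centers $x_1,\dots,x_s$.

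We attach to $x_i$ a versal family $D_i\to T_i$ with an origin. If $x_i$ is a smooth point, take $\mathbb P^1\to\operatorname{Spec}k$, with the origin marked if $x_i\in P$. If $x_i$ is a node, take the conic $uv=tw^2$ over $\mathbb A^1$, with its node as origin. After étale localization at $b$, versality gives a smooth morphism $B\to\prod T_i$ such that $x_i\in C$ and the origin of $D_i\times_{T_i}B$ have a common étale neighborhood over $B$, respecting the markings.

Consider a deformation of our modification over a henselian local $B$-scheme $T$. Its centers form a closed set which is finite over $T$, and so splits into local pieces, one for each $x_i$. The $i$-th piece lifts uniquely to the common neighborhood and embeds into $D_{i,T}$. By Nisnevich gluing of algebraic spaces, such deformations are therefore equivalent to tuples of deformations of the corresponding modifications of the $D_i$. The equivalence preserves the open subset of $T$ over which the modification is trivial.

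Now let $T$ be the henselization of a smooth chart of $\mathfrak R(C)$. We obtain a morphism
$$T\longrightarrow B\times_{\prod T_i}\prod\mathfrak R(D_i).$$
It is formally smooth, by the same equivalence over Artin rings, and hence flat. Scheme-theoretic closure commutes with flat pullback. So over $T$ the substack $\mathfrak H(C)$ is the preimage of
$$B\times_{\prod T_i}\prod\mathfrak H(D_i).\tag{1}$$
Each $\mathfrak H(D_i)$ is integral and dominates $T_i$, which is a point or a line. Thus (1) is flat over $B$. This proves the first assertion, the relative dimension being zero because $\mathfrak M$ is dense in $\mathfrak H$. The second also follows from (1).

For the third, let $B'\subset B$ be the smooth divisor along which a node $x\notin\{x_1,\dots,x_s\}$ persists. The partial normalization $C'\to B'$ is versal, and $B'\to\prod T_i$ is still smooth. We may use the same neighborhoods for $C'$. Then $\mathfrak H(C')$ and $\mathfrak H(C)\times_BB'$ are both given by the restriction of (1) to $B'$. The case of an arbitrary family follows by base change. ∎

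## 2. Tight Maps

Put $X=C\times V$ and let $r:X\to C$ be the projection. For a modification $\Gamma$ and a morphism $f:\Gamma\to V$, write
$$\varphi=(p,f):\Gamma\to X,\qquad F=\varphi_*\mathcal O_\Gamma .$$
The *class* of $f$ is $L\mapsto\chi(f^*L)-\chi(\mathcal O_\Gamma)$.

Call a coherent sheaf on $X$ *vertical* if it is supported in dimension at most one and over finitely many closed points of $C$. Call it *null* if it is vertical and $H^0=H^1=0$. A non-zero null sheaf has one-dimensional support.

Suppose that $\varphi$ is finite. Then $R^1r_*F=0$, and the support of $F$ has fibers of dimension at most one over $C$. It follows that
$$\text{a vertical quotient of }F\text{ has }H^1=0,\text{ and so is null as soon as }H^0=0.\tag{2}$$

**Definition 2.1.** The map $f$ is *tight* if, on every geometric fiber, $\varphi$ is finite and $F$ has no non-zero null quotient. For a family $C$, let $M(C,\beta)$ be the stack of tight maps of class $\beta$ whose modification lies in $\mathfrak H(C)$.

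**Lemma 2.2.** *Over a field, let $F$ and $F'$ come from tight maps. An $\mathcal O_X$-linear map $F\to F'$ which kills $1$ is zero.*

*Proof.* Away from the centers $F$ is generated by $1$, so the image $N$ is vertical. Then $r_*N$ is a torsion subsheaf of $r_*F'=\mathcal O_C$, and so vanishes. By (2), $N$ is null. Hence $N=0$. ∎

**Theorem 2.3.** *The stack $M(C,\beta)$ is an algebraic space, proper over $B$. It is open in the stack of all morphisms to $V$ from the universal curve over $\mathfrak H(C)$.*

*Proof.* The assertions are local and stable under base change, so let $C$ be versal and $B$ affine and connected. Choose a very ample $\mathcal O_C(1)$ with $H^1=0$ on the fibers, and put $\mathcal O_X(1)=\mathcal O_C(1)\boxtimes\mathcal O_V(1)$.

*Openness.* Finiteness of $\varphi$ is an open condition. By (2), a non-zero quotient $N$ of $F$ is null exactly when
$$\chi\big(N\otimes(\mathcal O_C(a)\boxtimes\mathcal O_V(b))\big)=cb\quad\text{for all }a,b,$$
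for some $c$ with $0<c\le|\beta|$. These quotients form a proper Quot scheme, so tightness is open.

*Finite type.* The sheaf $F(1)$ is a quotient of a sum of copies of $F\otimes\mathcal O_C(1)$. Hence
$$H^1(F(1))=0.\tag{3}$$
So the sheaves $F$ are $2$-regular with fixed Hilbert polynomial, and form a bounded family. The algebra structure and the lift $y$ are data of finite type.

*Automorphisms.* If $\sigma$ is an automorphism of the $\mathcal O_X$-algebra $F$, then $\sigma-1=0$ by Lemma 2.2. The lemma also shows that all $\mathcal O_X$-linear derivations vanish. The automorphism group schemes are trivial, so we have an algebraic space.

*Separatedness.* Let $T$ be the spectrum of a discrete valuation ring with uniformizer $t$. Let $F,F'$ be two tight extensions of the same generic fiber. Take $m\ge0$ minimal with $t^mF\subset F'$. If $m>0$, multiplication by $t^m$ gives a non-zero map $F/tF\to F'/tF'$ which kills $1$, contradicting Lemma 2.2. So $F\subset F'$, and by symmetry $F=F'$. The lifts $y$ then agree as well.

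*Properness.* The sheaf $\mathcal O_X(1)$ embeds $X$ in $C\times\mathbb P^N$ over $C$. This makes $M(C,\beta)$ a closed subspace of a space of tight maps to $\mathbb P^N$. By (3) and the Euler sequence, the latter space is smooth over $\mathfrak H(C)$ along $M(C,\beta)$. So $M(C,\beta)$ lies in the closure of the locus where $\Gamma=C$ is smooth. It suffices to prove that this closure is proper. By Chow's lemma we need only test the valuative criterion on traits $T$ whose generic point lies in that locus.

So let $V=\mathbb P^N$, let $C\to T$ have smooth generic fiber, and let $f$ be defined on this fiber. Choose a regular model $\widetilde C\to C$ to which $f$ extends. The surface $C$ has rational singularities, so the derived direct image of $\mathcal O_{\widetilde C}$ is $\mathcal O_C$ [Li]. Let $F_0$ be the direct image of $\mathcal O_{\widetilde C}$ on $X$. By the Leray sequence, $Rr_*F_0=\mathcal O_C$.

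The sheaf $F_0/\mathcal O_X\!\cdot\!1$ is vertical, and every null quotient of $F_0$ factors through it. We may therefore choose a null quotient $N=F_0/F$ of maximal degree. Then $Rr_*F=\mathcal O_C$, so (2) holds for $F$. By maximality, $F$ has no non-zero null quotient. Thus every map from $F$ to a vertical sheaf without sections is zero.

In particular $\operatorname{Hom}(F,N)=0$. This says that the vertical sheaf $\mathcal Hom(F,N)$ has no sections. So the multiplication map
$$F\longrightarrow\mathcal Hom(F,N)$$
is zero too, which means that $F$ is a subalgebra of $F_0$.

Put $\Gamma=\operatorname{Spec}_XF$. It is flat over $T$, and $y$ extends by properness. It is a modification whose closed fiber is tight. It lies in $\mathfrak H$ because its generic fiber does. ∎

## 3. Virtual Classes

Let $\pi:\Gamma\to M=M(C,\beta)$ be the universal curve. As for any space of maps from a flat proper curve to a smooth variety, $(R\pi_*f^*T_V)^\vee$ is a perfect obstruction theory for $M\to\mathfrak H(C)$. No Gorenstein hypothesis is needed: the map $f^*\Omega_V\to\pi^*L_{M/\mathfrak H(C)}$ gives the required morphism by the projection formula.

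We shall need an explicit resolution. Choose a surjection $\mathcal G=\mathcal O_X(-m)^{\oplus a}\to T_V$ on $X$. Our curves form a bounded family and have no embedded points, so for large $m$ the bundle $\varphi^*\mathcal G$ has no sections on the fibers. If $\mathcal G'$ is the kernel of the surjection, then
$$R\pi_*f^*T_V=[\,R^1\pi_*\varphi^*\mathcal G'\to\mathcal E\,],\qquad \mathcal E=R^1\pi_*\varphi^*\mathcal G,\tag{4}$$
is a complex of vector bundles.

The stack $\mathfrak H(C)$ has pure dimension $\dim B$. So the relative intrinsic normal cone defines a cone of pure dimension in $\mathcal E$. Its intersection with the zero section is the virtual class [BF, §7], [Kr, §5]. This class is independent of the resolution and has dimension
$$\dim B+\chi(\mathcal O_{C_b})\dim V-\beta(\omega_V).$$

Let $V^P\to B$ be the smooth projective scheme of maps from $P$ to $V$. Composition with $y$ gives a proper morphism $\operatorname{ev}:M\to V^P$.

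**Definition 3.1.** We set
$$Z(C)=\sum_\beta q^\beta\operatorname{ev}_*[M(C,\beta)]^{\rm virt}\in A^*(V^P)[[q]].$$

Suppose that $C$ is obtained from $C'$ by gluing some pairs of marked sections. Let $M^\Delta\subset M(C',\beta)$ be the preimage of the corresponding diagonals. Gluing the lifts of these sections gives a modification $\overline\Gamma$ of $C$. Over $M^\Delta$ it carries a map $\bar f$ to $V$, and it is finite over $C\times V$, though perhaps not tight. The space $M^\Delta$ is open in the stack of maps $\overline\Gamma\to V$ over $\mathfrak H(C')$. So it has a virtual class, defined by (4) for $\overline\Gamma$.

**Proposition 3.2.**

1. *The class $Z(C)$ commutes with pullback of families.*
2. *The class $Z(C_1\amalg C_2)$ is the product over $B$ of $Z(C_1)$ and $Z(C_2)$.*
3. *We have $[M^\Delta]^{\rm virt}=\Delta^![M(C',\beta)]^{\rm virt}$.*
4. *If $C$ has connected fibers, then $M(C,0)=B\times V$, with virtual class $c_{\rm top}(R^1\pi_*\mathcal O_C\boxtimes T_V)$.*

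*Proof.* We use the compatibility of virtual classes with Gysin pullback on the base, with products, and with compatible triangles of obstruction theories; see [BF, §7] and, for singular bases, [KKP] and [M, §4]. We apply these only to fundamental cycles. In that case their proofs give explicit rational equivalences between cones, and are valid in the integral Chow groups of [Kr].

By flatness, the Gysin pullback of $[\mathfrak H(C)]$ along $B'\to B$ is $[\mathfrak H(C_{B'})]$. This gives (1). Assertion (2) follows from (1) and Proposition 1.2(2). For (3), the compatible triangle comes from the sequence
$$0\to\bar f^*T_V\to f^*T_V\to\bigoplus T_V\to0$$
on $\overline\Gamma$, with one summand at each glued point, exactly as in the proof of Axiom III in [B]. In (4), finiteness of $\varphi$ forces $\Gamma=C$, and $f$ is constant. The space is smooth over $B$, with the stated obstruction bundle. ∎

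The stacks $\overline M_{g,n}$ and $B\mathbb G_m^2$ are approximated by smooth quasi-projective schemes in the sense of [EG]. By (1), the class $Z$ is therefore also defined over these stacks. In particular we get
$$Z_{g,n}=\sum q^\beta Z_{g,n,\beta}\in A^*(\overline M_{g,n}\times V^n)[[q]].$$

# Part II. Gromov-Witten Invariants

## 4. Axioms

If $a$ and $\kappa$ are classes on $Y\times V\times V$, with $Y$ smooth, we write $\langle a,\kappa\rangle$ for the pushforward of $a\cdot\kappa$ to $Y$. The class of the diagonal of $V$ is $\Delta$.

A class $\beta$ is *simple* if it cannot be written as $2\gamma+\gamma'$, where $\gamma$ is the class of a rational curve in $V_{\bar k}$ and $\gamma'\in H_2(V)^+$. Summands of simple classes are simple.

**Definition 4.1.** A *Gromov-Witten system* for $V$ over a subring $\Lambda\subset\mathbb Q$ is a collection
$$I_{g,n}=\sum q^\beta I_{g,n,\beta},\qquad I_{g,n,\beta}\in A^*(\overline M_{g,n}\times V^n)\otimes\Lambda,\qquad 2g+n\ge3,$$
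with the following properties.

1. *(Grading and symmetry.)* The class $I_{g,n,\beta}$ has dimension $(1-g)(\dim V-3)-\beta(\omega_V)+n$ and is $S_n$-invariant.
2. *(Mapping to a point.)* The class $I_{g,n,0}$ is the pushforward of $c_{\rm top}(R^1\pi_*\mathcal O\boxtimes T_V)$ from $\overline M_{g,n}\times V$.
3. *(Splitting.)* The pullbacks of $I_{g,n}$ under the two kinds of gluing morphism are $\langle I_{g_1,n_1+1}\times I_{g_2,n_2+1},\Delta\rangle$ and $\langle I_{g-1,n+2},\Delta\rangle$.
4. *(Simple classes.)* If $\beta$ is simple, then $I_{g,n,\beta}$ maps to $GW_{g,n,\beta}$ in the rational Chow group.

Let $\pi:\overline M_{g,n+1}\to\overline M_{g,n}$ and $\rho:V^{n+1}\to V^n$ forget the last point. We say that the system *forgets tails* if
$$\rho_*I_{g,n+1,\beta}=\pi^*I_{g,n,\beta},\qquad \pi_*\rho_*\big(c_1(L)_{n+1}\cdot I_{g,n+1,\beta}\big)=\beta(L)\,I_{g,n,\beta}$$
for all $L\in\operatorname{Pic}V$, and $\rho_*I_{0,3,\beta}=0$ for $\beta\ne0$. These are the Fundamental Class and Divisor Axioms of [KM].

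A *tree-level* system is defined in the same way with $g=0$ only. A *rooted* system is a tree-level system in which one marked point is distinguished, and symmetry is required only in the others. In the splitting axiom, the node serves as root on the component not containing the original root.

By [B] and [P], the classes $GW$ form a system over $\mathbb Q$ which forgets tails. By Section 3, the classes $Z_{g,n}$ satisfy Axioms (1) and (2).

## 5. Comparison with Stable Maps

In any characteristic, stable maps of fixed genus and degree to a projective scheme form a proper Artin stack with finite stabilizers and projective coarse moduli space [AO, §2]. We write $\mathfrak M_{g,n}$ for the stack of connected prestable $n$-pointed curves of genus $g$.

**Proposition 5.1.** *The classes $Z_{g,n}$ satisfy Axiom (4).*

*Proof.* We work over $\overline M_{g,n}$, that is, over each of its approximations. A reduced irreducible curve in a fiber of $p$ has $H^1(\mathcal O)=0$, and so is rational. Let $\beta$ be simple and $\varphi$ finite of class $\beta$. Then all multiplicities in the cycle $\varphi_*[\Gamma]$ equal one. So $\Gamma$ is reduced and $\mathcal O_X\to F$ has a cokernel of finite length. In particular the map is tight.

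Let $\mathfrak H'$ be the open part of $\mathfrak H(C)$ where $\Gamma$ is reduced. Let $\mathfrak N$ be the stack of reduced modifications together with a stable map $c:(\widetilde C,\tilde x)\to\Gamma$ such that $c(\tilde x)=y$ and $Rc_*\mathcal O_{\widetilde C}=\mathcal O_\Gamma$.

*Claim 1. The morphism $\mathfrak N\to\mathfrak M_{g,n}$ given by $\widetilde C$ is étale.*

The curve $C$ is the stabilization of $\widetilde C$. Given an infinitesimal deformation of $\widetilde C$, the direct images of its structure sheaf on $\Gamma$ and on $C$ are flat, because the first higher direct images vanish. They give the unique compatible deformations of $\Gamma$ and $C$.

It follows that the locus where $\widetilde C=\Gamma=C$ is smooth is dense in $\mathfrak N$. So $\mathfrak N$ maps birationally to $\mathfrak H'$. This morphism is representable, since the curves contracted by $c$ are stable of genus zero.

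*Claim 2. The morphism $\mathfrak N\to\mathfrak H'$ is proper.*

The stack $\mathfrak N$ is open in a proper stack of stable maps to the fibers of $\Gamma$. To see that it is closed, consider a trait with generic point in the dense locus above. The surface $\Gamma$ has smooth generic fiber and reduced closed fiber, so it is normal and $c_*\mathcal O=\mathcal O$. Since $C$ has rational singularities, $R^1(pc)_*\mathcal O=0$. The Leray sequence gives $R^1c_*\mathcal O=0$.

*Claim 3. We have $\overline M_{g,n}(V,\beta)=M(C,\beta)\times_{\mathfrak H'}\mathfrak N$.*

A stable map gives a morphism $\widetilde C\to C\times V$ which contracts only rational trees. So its Stein factorization $\Gamma$ is flat and commutes with base change, and it is tight by the first paragraph. The inverse construction is $(f,c)\mapsto fc$.

By the projection formula, the obstruction theories correspond under Claim 3. Virtual classes are preserved by pushforward along a proper birational change of base [HW]. This proves the proposition. ∎

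**Lemma 5.2.** *Let $Y$ be a projective scheme of dimension at most one over an algebraically closed field, with $H^1(\mathcal O_Y)=0$. A vector bundle $\mathcal T$ which is globally generated on each reduced irreducible component of $Y$ is globally generated. In particular $H^1(\mathcal T)=0$.*

*Proof.* The hypotheses pass to closed subschemes, so we use noetherian induction. Let $\mathcal I$ be the ideal of a reduced component $Y_1$. Since $H^0(\mathcal O_{Y_1})$ consists of constants, $H^1(\mathcal I)=0$. The annihilator of $\mathcal I$ is non-zero at the generic point of $Y_1$. So $\mathcal I$ is a module on a smaller subscheme, on which $\mathcal T$ is globally generated. Hence $H^1(\mathcal I\otimes\mathcal T)=0$, and all sections of $\mathcal T|_{Y_1}$ extend to $Y$. ∎

**Proposition 5.3.** *If $V$ is convex, the classes $Z_{0,n}$ form a tree-level system over $\mathbb Z$. It forgets tails and lifts the system of [BM].*

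*Proof.* For $f:\mathbb P^1\to V$ the bundle $f^*T_V$ is globally generated, since a negative summand would acquire $H^1$ on a double cover. By Lemma 5.2, the morphisms
$$M(C,\beta)\to\mathfrak H(C),\qquad \overline M_{0,n}(V,\beta)\to\mathfrak M_{0,n}\times V$$
are smooth, the second being given by evaluation at any one marked point. So the space $M_n^\circ$ of maps from smooth curves is dense both in $M(C,\beta)$ and in the coarse space $\mathsf M_n$ of $\overline M_{0,n}(V,\beta)$.

The pushforward of a fundamental cycle depends only on its generic points. Thus $Z_{0,n,\beta}$ is the pushforward of $[\mathsf M_n]$, and it lifts the class of [BM].

*Splitting.* The generic points of the preimage of a boundary divisor of $\overline M_{0,n}$ are maps from stable curves with one node. There the maps have no automorphisms and $\mathsf M_n\to\overline M_{0,n}$ is smooth. So the pullback of $[\mathsf M_n]$ is the sum, over $\beta=\beta_1+\beta_2$, of the closures of $M^\circ_{n_1+1}\times_VM^\circ_{n_2+1}$.

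By the smoothness above, this fiber product is transverse and is dense in $\mathsf M_{n_1+1}\times_V\mathsf M_{n_2+1}$. Hence $\Delta^!([\mathsf M_{n_1+1}]\times[\mathsf M_{n_2+1}])$ is also its closure.

*Forgetting tails.* The space $M^\circ_{n+1}$ is dense in $\mathsf M_{n+1}$ and in $\mathsf M_n\times_{\overline M_{0,n}}\overline M_{0,n+1}$. This gives the first identity. The generic fibers of $\mathsf M_{n+1}\to\mathsf M_n$ are curves on which $L$ has degree $\beta(L)$. This gives the second. Finally, for $\beta\ne0$, reparametrization shows that $M_3^\circ\to V^2$ has positive-dimensional fibers. ∎

## 6. Splitting

Gluing two tight maps need not give a tight map. So there is no morphism between the spaces on the two sides of the splitting axiom. They are isomorphic away from the locus where the node is a center, and this will be enough.

A *triple* over a $k$-scheme $Y$ of finite type is $D=(M,\mathcal E,z)$, where $M$ is an algebraic space proper over $Y$, $\mathcal E$ is a vector bundle on $M$, and $z$ is a cycle on $M$. Its class $[D]\in A_*(Y)$ is the pushforward of $c_{\rm top}(\mathcal E)\cap z$.

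**Lemma 6.1.** *Let $Y=U_1\cup\dots\cup U_m$ be an open cover. Let $D_S$ be a triple over $Y$ for each $S\subset\{1,\dots,m\}$. Suppose we are given isomorphisms $D_S\cong D_{S\cup\{i\}}$ over $U_i$, for $i\notin S$, which commute over the $U_i\cap U_j$. Then*
$$\sum_S(-1)^{|S|}[D_S]=0.$$

*Proof.* Let $\theta$ be an isomorphism of triples $D$ and $D'$ over an open set $U$. We first construct a triple $\delta(D,D',\theta)$ over $Y\setminus U$ whose class in $Y$ is $[D]-[D']$.

Let $G\to M\times_YM'$ be the Grassmannian of subspaces of $\mathcal E\oplus\mathcal E'$ of the same rank as $\mathcal E$, with tautological bundle $\mathcal S$. The images of the maps $(\lambda,\mu\theta):\mathcal E\to\mathcal E\oplus\mathcal E'$ give an embedding
$$M_U\times\mathbb P^1\longrightarrow G\times\mathbb P^1 .$$
Let $z_0$ and $z_\infty$ be the fibers of the closure of $z|_U\times\mathbb P^1$ at $\mu=0$ and $\lambda=0$. They are rationally equivalent cycles on $G$.

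For a cycle $a$, write $\partial a$ for its part lying over $Y\setminus U$. On the support of $z_0-\partial z_0$ we have $\mathcal S=\mathcal E$, and this cycle pushes forward to $z-\partial z$. The analogous statement holds for $z_\infty$ and $D'$. So we may take
$$\delta(D,D',\theta)=(M,\mathcal E,\partial z)\amalg(M',\mathcal E',-\partial z')\amalg(G,\mathcal S,\partial z_\infty-\partial z_0),$$
restricted to $Y\setminus U$.

This construction is functorial for isomorphisms and commutes with restriction to open subsets of $Y$. Apply it with $U=U_m$ to the pairs $D_S,D_{S\cup\{m\}}$. The resulting triples over $Y\setminus U_m$ satisfy the hypothesis for $m-1$. We conclude by induction, since for $m=0$ the scheme $Y$ is empty. ∎

**Proposition 6.2.** *Let the family $C$ be obtained by gluing $m$ pairs of marked sections to nodes $x_1,\dots,x_m$. Let $C^S$ be the family in which the pairs indexed by $S$ are left unglued, and let $Z^S$ be the contraction of $Z(C^S)$ with $\Delta$ at these pairs. Then $\sum_S(-1)^{|S|}Z^S$ has no terms of degree less than $m$.*

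*Proof.* Fix $\beta$ with $|\beta|<m$. Let $M_S\subset M(C^S,\beta)$ be the preimage of the diagonals, with glued curve $\overline\Gamma\to X=C\times V$. We use the same bundle $\mathcal G$ in (4) for all $S$, obtaining cones in vector bundles $\mathcal E_S$ on $M_S$.

Let $D_S$ consist of $\mathbb P(\mathcal E_S\oplus\mathcal O)$, its universal quotient bundle, and the closure of the cone. By [F, Proposition 3.3] and Proposition 3.2(3), its class in $V^P$ is $Z^S_\beta$.

Embed $X$ in $\mathbb P^N\times B$. The Chow form of the direct image of $\mathcal O_{\overline\Gamma}$ defines a morphism from $M_S$ to a projective space $\mathbb P$ which does not depend on $S$ [KnM]. The Chow form determines the image of $\overline\Gamma$ in $X$.

Let $Y\subset\mathbb P\times V^P$ be the union of the images of the $M_S$. Let $U_i\subset Y$ be the locus where the image of $\overline\Gamma$ contains no curve over $x_i$. It is open, by properness of the $M_S$. Since $|\beta|<m$, the $U_i$ cover $Y$.

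Tightness is a condition at the centers only. So over $U_i$, Proposition 1.2(3) identifies
$$M_S\to\mathfrak H(C^S)\qquad\text{with}\qquad M_{S\cup\{i\}}\to\mathfrak H(C^{S\cup\{i\}}),$$
together with the curves $\overline\Gamma\to X$. It therefore identifies the bundles and the cones. These identifications commute, and Lemma 6.1 applies. ∎

We regard $A^*(V\times V)$ as a ring under composition of correspondences, with unit $\Delta$ and transposition $a\mapsto a^t$.

**Theorem 6.3.** *There is a series*
$$K(z,w)=\Delta+\sum_{\beta\ne0}q^\beta K_\beta(z,w),\qquad K_\beta\in A^*(V\times V)[z,w],$$
*with $K_\beta$ homogeneous of degree $\dim V+\beta(\omega_V)$ and $K(z,w)^t=K(w,z)$, which has the following property. If the family $C$ is obtained from $C'$ by gluing marked sections $x',x''$, with cotangent classes $\psi',\psi''$, then*
$$Z(C)=\langle Z(C'),K(\psi',\psi'')\rangle .$$

*Proof.* Let $\Pi'=\mathbb P(T_{x'}\oplus\mathcal O)$ and $\Pi''=\mathbb P(T_{x''}\oplus\mathcal O)$, each marked at $0$ and $\infty$. We write $\Pi'$ with $\infty$ on the left and $\Pi''$ with $\infty$ on the right. Consider words
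$$\omega=j_0\,\Pi_1\,j_1\cdots\Pi_s\,j_s,\qquad \Pi_i\in\{\Pi',\Pi''\},\quad j_i\in\{\mathsf n,\mathsf d\}.$$
Such a word describes a chain leading from $x'$ to $x''$. Glue the two sections at each joint $\mathsf n$, take $Z$ of the resulting family, and contract with $\Delta$ at each joint $\mathsf d$. Call the result $[\omega]$. Thus
$$[\mathsf n]=Z(C),\qquad[\mathsf d]=\langle Z(C'),\Delta\rangle .$$

Blow up $x'\times0$ in $C'\times\mathbb A^1$, and attach the chain along the strict transform of $x'\times\mathbb A^1$. The fibers over $1$ and $0$ correspond to $\omega$ and $\mathsf n\Pi'\omega$. Proposition 3.2(1) and homotopy invariance give the first of the identities
$$[\omega]=[\mathsf n\Pi'\omega],\qquad[\omega]=[\omega\Pi''\mathsf n].\tag{5}$$
The second is obtained in the same way at $x''$.

All the curves obtained from $C$ by these operations are projective. Indeed, the ideal of the exceptional divisor is ample relative to the blowup and trivial along the sections to be glued, so it descends to the glued curve. Partial normalizations of projective curves are again projective.

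Now extend $[\omega]$ linearly in each joint, and put $\varepsilon=\mathsf n-\mathsf d$. By Proposition 6.2, a word containing $\varepsilon$ at least $m$ times has no terms of degree less than $m$. We may therefore substitute $\mathsf n=\mathsf d+\varepsilon$ in (5) and iterate:
$$[\omega]=\sum_{a\ge0}[\mathsf d\,\Pi'(\varepsilon\Pi')^a\omega],\qquad[\omega]=\sum_{b\ge0}[\omega(\Pi''\varepsilon)^b\Pi''\,\mathsf d].$$
Applying both formulas to $\omega=\varepsilon$ gives
$$[\mathsf n]=[\mathsf d]+\sum_{a,b\ge0}[\mathsf d\,u_{ab}\,\mathsf d],\qquad u_{ab}=\Pi'(\varepsilon\Pi')^a\,\varepsilon\,(\Pi''\varepsilon)^b\Pi''.$$

By Proposition 3.2(2), $[\mathsf d\,u_{ab}\,\mathsf d]=\langle Z(C'),Z(u_{ab})\rangle$, where $Z(u_{ab})$ is the class of the chain alone, marked at its two ends. This chain is pulled back from $B\mathbb G_m^2$. So $Z(u_{ab})$ is the value at $(\psi',\psi'')$ of a universal series with coefficients in
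$$A^*(B\mathbb G_m^2\times V\times V)=A^*(V\times V)[z,w].$$
It has no terms of degree at most $a+b$. Put $K=\Delta+\sum Z(u_{ab})$. Homogeneity follows from the dimension formula, and symmetry from reflecting the chains. ∎

**Corollary 6.4.** *If $V$ is convex, then $K=\Delta$. For any $V$, the coefficient $K_\beta$ is torsion for every simple $\beta\neq0$.*

*Proof.* Let $V$ be convex. Compare Theorem 6.3 with the splitting of Proposition 5.3, by induction on $|\beta|$. The difference in class $\beta$ is
$$\langle Z_{0,n+1,0}\times Z_{0,n+1,0},\,K_\beta(\psi',\psi'')\rangle=0 .$$
The two factors are small diagonals. Projecting to one copy of $V$ on each side, we find $K_\beta(\psi',\psi'')=0$ on $\overline M_{0,n+1}^{\,2}\times V^2$.

The class $\psi$ is the pullback of the hyperplane class under Kapranov's birational morphism $\overline M_{0,n+1}\to\mathbb P^{n-2}$. Taking $n$ large gives $K_\beta=0$. The second assertion is proved in the same way with rational coefficients, using Proposition 5.1 and the splitting of $GW$. ∎

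## 7. Motivic Gromov-Witten Classes

**Theorem 7.1.** *Let $V$ be a smooth projective variety over any field.*

1. *There is a Gromov-Witten system for $V$ over $\mathbb Z[\frac12]$.*
2. *There is a rooted system for $V$ over $\mathbb Z$.*
3. *If $V$ is convex, the classes $Z_{g,n}$ form a Gromov-Witten system over $\mathbb Z$. Its tree-level part forgets tails and lifts the system of [BM].*

*Proof.* Assertion (3) follows from Propositions 5.1 and 5.3, Theorem 6.3 and Corollary 6.4. For (1) we invert $2$.

*The square root.* The series $K(z,-z)$ is fixed by the anti-involution $a(z)\mapsto a(-z)^t$. Hence so is
$$R(z)=\sum_{m\ge0}\binom{1/2}{m}\big(K(z,-z)-\Delta\big)^m ,$$
whose coefficients are defined over $\mathbb Z[\frac12]$. Thus $R(z)R(-z)^t=K(z,-z)$, and there is a unique series $E$ with
$$K(z,w)-(z+w)E(z,w)=R(z)R(w)^t.\tag{6}$$
It has no term of degree zero, and $E(z,w)^t=E(w,z)$.

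*Powers of $E$.* Put $\mathcal Y=[(B\mathbb G_m\times V)^2/S_2]$. Since $E$ is symmetric, it is the pullback of one half of its pushforward to $\mathcal Y$. Represent the coefficients of this latter series by cycles on vector bundles over $\mathcal Y$, once and for all.

Up to any given degree, we may pull these cycles back to a single bundle $\mathcal W$. The $j$-th external power of the resulting series of cycles is $S_j$-invariant, so it descends to $[\mathcal W^j/S_j]$ (compare [Bro]). This gives a series of classes $E^{[j]}$ on $[\mathcal Y^j/S_j]$. It has no terms of degree less than $j$. The pullback of $E^{[a+b]}$ to $[\mathcal Y^a/S_a]\times[\mathcal Y^b/S_b]$ is $E^{[a]}\times E^{[b]}$.

*The sum over graphs.* Let $C\to B$ be versal. Let $B_j$ parametrize a point $b\in B$ together with an unordered set of $j$ nodes of $C_b$. It is smooth, and $\iota_j:B_j\to B$ is finite and unramified of codimension $j$.

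Normalizing the chosen nodes gives a family $C_j$ over $B_j$, marked by $P\amalg Q_j$, where $Q_j$ is the scheme of branches. The cotangent lines and the values at $Q_j$ define a morphism $V^{Q_j}\to[\mathcal Y^j/S_j]$. Put
$$W(C)=\sum_{j\ge0}\iota_{j*}\langle Z(C_j),E^{[j]}\rangle ,$$
where the bracket now denotes pushforward along $V^{Q_j}$. This class commutes with pullback of versal families and is multiplicative for disjoint unions.

Let $\xi:B'\to B$ parametrize a node with ordered branches, and let $C'$ be the normalization at this node. According to whether or not the node is among the chosen ones,
$$B'\times_BB_j=B'_{j-1}\amalg B'_j .$$
On $B'_j$ the intersection is transverse, and Theorem 6.3 applies at the distinguished node. On $B'_{j-1}$ there is an excess line bundle $T_{x'}\otimes T_{x''}$, and $E^{[j]}$ restricts to $E^{[j-1]}\times E$. The excess intersection formula [F, §§6.3, 6.6] gives
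$$\xi^*W(C)=\big\langle W(C'),\,K(\psi',\psi'')-(\psi'+\psi'')E(\psi',\psi'')\big\rangle.\tag{7}$$

*The system.* Take $W$ on $\overline M_{g,n}$. For each $i$, contract the $i$-th copy of $V$ with the first factor of the correspondence $R(\psi_i)$. Call the result $I_{g,n}$.

Equations (6) and (7) give the splitting axiom. Grading and symmetry are preserved, and $I_{g,n,0}=Z_{g,n,0}$. In non-zero simple classes the coefficients of $R$, and of $E^{[j]}$ for $j>0$, are torsion by Corollary 6.4. So Axiom (4) follows from Proposition 5.1. This proves (1).

For (2), note that the nodes of a stable rooted curve of genus zero are distinguished by the partitions they induce. Their branches are ordered, with $x'$ on the side of the root. So $W$ can be defined using ordinary products of any series $E$, with neither symmetry nor division. Take
$$E(z,w)=\frac{K(z,w)-K(z,-z)}{z+w}.$$
Then the kernel in (7) is $K(\psi',-\psi')$. Contracting with $K(\psi_i,-\psi_i)$ at every marked point other than the root gives a rooted system over $\mathbb Z$. ∎

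## 8. Denominators

**Theorem 8.1.** *Let $k$ be any field and $\Lambda\subset\mathbb Q$ a subring.*

1. *Every smooth projective $k$-variety has a Gromov-Witten system over $\Lambda$ if and only if $\frac12\in\Lambda$.*
2. *Every smooth projective $k$-variety has a Gromov-Witten system over $\Lambda$ which forgets tails if and only if $\Lambda=\mathbb Q$.*

*The same assertions hold for tree-level systems.*

Sufficiency follows from Theorem 7.1 and from [B], [P]. Necessity follows from the two propositions below.

The varieties in these propositions are cellular and defined over $\mathbb Z$. By [P], their numerical invariants $GW$ do not depend on the ground field, so we compute these over $\mathbb C$. Projective bundles parametrize lines.

On such a variety, a tree-level system gives numbers $\langle a,b,c\rangle_\beta\in\Lambda$. Using the intersection pairing, define a product $a*b=\sum q^\beta(a*b)_\beta$ by
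$$((a*b)_\beta,c)=\langle a,b,c\rangle_\beta .$$
Splitting on $\overline M_{0,4}$ says that
$$(a*b,\,c*d)\text{ is symmetric in }a,b,c,d.\tag{8}$$

**Proposition 8.2.** *Let $V\subset\mathbb P(\mathcal O(1)\oplus\mathcal O^3\oplus\mathcal O(-1))$ be the quadric bundle over $\mathbb P^1$ with equation*
$$x_+x_-+y_1^2-y_2y_3=0 .$$
*If this fourfold has a tree-level system over $\Lambda$, then $\frac12\in\Lambda$.*

*Proof.* Let $h$ be the class of a fiber and $H$ the relative hyperplane class, so that $c_1(V)=3H+2h$. Let $e$ be the class of a line in a fiber. Consider the sections $\ell=\mathbb P(\mathcal O(1))$ and $m=\mathbb P(\mathcal O(-1))$. We have $H\ell=-1$ and $Hm=1$.

The classes $e$ and $\ell$ freely generate $H_2(V)^+$, and $c_1(e)=3$, $c_1(\ell)=-1$. The classes $\ell$, $e$ and $c=e+\ell$ are simple.

The divisor $D=\{x_-=0\}$ has class $H-h$ and is disjoint from $m$. The surface $L=\{x_-=y_1=y_2=0\}$ satisfies $DH=2L$, $hL=e$ and $HL=\ell$. Hence
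$$L^2=-1,\qquad hH\cdot L=1,\qquad DL=\ell-e,\qquad D\cdot hH=2e.$$

We first compute in the three simple classes.

*Class $\ell$.* The only curve is $\ell$ itself, with normal bundle $\mathcal O(-1)^3$. So $(h*h)_\ell=\ell$. Invariants with an insertion $1$ vanish.

*Class $e$.* The lines meeting $m$ sweep out the divisor $\{x_+=0\}$, of class $H+h$, once. So
$$(D*m)_e=H+h,\qquad(m*m)_e=2e .$$

*Class $c$.* The irreducible curves are the sections with $x_-=0$ and with $y$ a constant point of the conic $y_1^2=y_2y_3$. Their normal bundle is $\mathcal O(1)\oplus\mathcal O\oplus\mathcal O(-1)$. The other curves consist of $\ell$ and a line meeting it. All are unobstructed and lie in $D$. So invariants with an insertion $m$ or $\mathrm{pt}$ vanish.

The curves through a general point of $D$ form a pencil which sweeps out a surface of class $L$ once. Now $e,m$ form a basis of the curve classes, with $De=1$ and $Dm=0$. So for a surface class $x$ and a curve class $z$, the two-point invariant is $(xL)(zD)$. Since $Dc=-1$, we get
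$$(D*x)_c=-(xL)\,D .$$

Now we apply (8) three times. Terms not written vanish by the grading or by the computations above.

In class $2\ell$, the identity $(h*1,h*1)=(h*h,1*1)$ reads $2\langle h,h,1\rangle_{2\ell}=\langle h,h,1\rangle_{2\ell}$. So $(h*h)_{2\ell}=0$.

In class $2e+\ell$, the identity $(D*m,m*x)=(D*x,m*m)$ reads
$$0=\langle H+h,m,x\rangle_c=\langle Dx,m,m\rangle_{2e+\ell}-2(xL).$$
Taking $x=hH$ gives $\langle e,m,m\rangle_{2e+\ell}=1$. Taking $x=L$ then gives
$$\langle\ell,m,m\rangle_{2e+\ell}=-1 .$$

In class $2c$, consider $(h*m,h*m)=(h*h,m*m)$. The left side lies in $2\Lambda$, because its terms occur in equal pairs, except for the square of $(h*m)_c=0$. On the right, $(h*h)_\gamma$ can be non-zero only for $\gamma=\ell$ and $\gamma=e+2\ell$. So the right side is
$$\langle\ell,m,m\rangle_{2e+\ell}+\big((h*h)_{e+2\ell},\,2e\big)\in-1+2\Lambda .$$
Thus $1\in2\Lambda$. ∎

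**Proposition 8.3.** *Let $p$ be a prime and $V=\mathbb P(\mathcal O(-1)^3\oplus\mathcal O^{p-1})$ over $\mathbb P^1$. If $V$ has a tree-level system over $\Lambda$ which forgets tails, then $\frac1p\in\Lambda$.*

*Proof.* Put $N=p+2=\dim V$. Let $h$ be the class of a fiber and $H$ the relative hyperplane class. Then
$$h^2=0,\qquad H^N=3hH^{N-1},\qquad hH^{N-1}=\mathrm{pt},\qquad c_1(V)=NH-h .$$
The semigroup $H_2(V)^+$ is generated by the basis $e,\ell$ dual to $H,h$. We show that $\langle H,H,\mathrm{pt}\rangle_{e+p\ell}$ is the usual Gromov-Witten invariant, and that the latter is not $p$-integral.

*Claim 1. For $d\le p$, the three-point numbers in the classes $d\ell$ and $e+d\ell$ agree with those of $GW$.*

Let $A_d$ be the operator $(H*{-})_{e+d\ell}$, and for $d>0$ let $B_d=(h*{-})_{d\ell}$. The Divisor Axiom gives $(h*{-})_{e+d\ell}=dA_d$, and $(H*{-})_{d\ell}=0$ for $d>0$. By (8), multiplication by $h$ and by $H$ commute. So for $d>0$,
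$$[H,B_d]=0,\qquad d\,[D,A_d]=\sum_{i=1}^d[B_i,A_{d-i}],\qquad\text{where }D=H-h/d .$$
The operators $A_0,A_1,B_1$ belong to simple classes. The image of $A_0$ is spanned by $1$ and $h$, and $A_0(\mathrm{pt})=h$.

Let $2\le d\le p$, and let $a,b$ be the differences between $A_d,B_d$ and the corresponding operators for $GW$. By induction,
$$d\,[D,a]=[b,A_0].\tag{9}$$
The operator $b$ is self-adjoint, commutes with $H$ and kills $1$. So $b(h)$ is orthogonal to the powers of $H$, and
$$b(h)=\lambda\,(H^{d+2}-3hH^{d+1})$$
for some $\lambda\in\mathbb Q$. This determines $b$, and shows that $b=0$ if $d=p$.

If $d<p$, define an operator $\Theta$ by $\Theta(D^i)=0$ and $\Theta(hD^i)=hD^{i+p-d}$, for $0\le i<N$. It commutes with $D$. By (9),
$$0=\operatorname{tr}([b,A_0]\Theta)=\operatorname{tr}(A_0[\Theta,b]).$$
On the other hand, $[\Theta,b]$ kills $1$, we have $b\Theta(h)=0$, and
$$\Theta b(h)=\lambda\Big(\frac{d+2}d-3\Big)\mathrm{pt}.$$
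So the trace is $\lambda(2-2d)/d$, and again $b=0$.

Thus $a$ commutes with $D$. It lowers codimension by $p+1-d$. So $a(1)=0$, and $a(h)=0$ if $d<p$. If $d=p$, then $a(h)$ is a scalar. Applying $a$ to the relation $D^N=(3-N/p)\,hD^{N-1}$ shows that this scalar vanishes, since $N\ne3p$. Hence $a=0$, which proves Claim 1.

*Claim 2. The usual invariant $\langle\mathrm{pt}\rangle_{e+p\ell}=\langle H,H,\mathrm{pt}\rangle_{e+p\ell}$ has $p$-adic valuation $-2$.*

Put $u=H-h$ and consider the series $\Phi=\sum_{a,d\ge0}q^{ae+d\ell}\Phi_{a,d}$, where
$$\Phi_{a,d}=\frac{\prod_{j\le0}(u+jz)^3}{\prod_{j\le a-d}(u+jz)^3\;\prod_{j=1}^a(H+jz)^{p-1}\;\prod_{j=1}^d(h+jz)^2}.$$
Let $t(z)=\sum q^\beta t_\beta(z)$ be the part of $z\Phi-z$ with non-negative powers of $z$. The toric mirror theorem [CCIT] states that, for every class $\gamma$,
$$(z\Phi-z-t(z),\gamma)=\sum_{\beta,n}\frac{q^\beta}{n!}\Big\langle t(-\psi),\dots,t(-\psi),\frac\gamma{z-\psi}\Big\rangle_{0,n+1,\beta}.$$
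Take $\gamma=\mathrm{pt}$ and the coefficient of $q^{e+p\ell}z^{-1}$. The left side is zero, because $u$ divides $\Phi_{1,p}$.

The term $\Phi_{a,d}$ is homogeneous of degree $d-aN$, so $t_{e+d\ell}=0$ for $d\le p$. Also $t_\ell=0$. The right side therefore consists of $\langle\mathrm{pt}\rangle_{e+p\ell}$, of $\langle t_{p\ell}(-\psi),\mathrm{pt}\rangle_e$, and of terms with at most $p/2$ insertions $t_{d\ell}$, where $2\le d<p$.

These last terms are $p$-integral. The insertions and the factor $1/n!$ are $p$-integral. The curve class is $e+d'\ell$ with $d'<p$, so the stable maps have no automorphism of order $p$. On such a stack, integral zero-dimensional classes have $p$-integral degree.

It remains to compute $\langle t_{p\ell}(-\psi),\mathrm{pt}\rangle_e$, which is an invariant of lines in a fiber $\mathbb P^{N-1}$. Away from the fixed point, the cotangent class at the moving point is $-H$. So
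$$\langle H^i(-\psi)^j,\mathrm{pt}\rangle_e=1\qquad(i\ge1,\ i+j=N-1),$$
and terms divisible by $h$ contribute nothing. Hence the invariant is $(p!)^{-2}$ times the sum of the coefficients of $x^i$, for $i\le p+1$, in
$$\prod_{j=0}^{p-1}(x-j)^3\equiv(x^p-x)^3\pmod p .$$
This sum is congruent to $-1$ modulo $p$. This proves Claim 2, the proposition, and Theorem 8.1. ∎

**Remarks.**

1. A rooted system makes the integral Chow motive of $V$, with the $q^\beta$ adjoined, an algebra over the operad $(\overline M_{0,n+1})_{n\ge2}$. In particular $A^*(V)[[q]]$ has a commutative and associative quantum product over $\mathbb Z$, in every characteristic. By Proposition 8.2, one cannot in general make the intersection pairing invariant as well.

2. Part I applies unchanged when $V$ varies in a smooth projective family over $B$, classes being evaluated on line bundles of the total space. Proposition 3.2(1) then says that the classes $Z_{g,n}$ are deformation invariant.

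3. Proposition 8.3 uses both the Fundamental Class Axiom and the Divisor Axiom. We do not know whether the former alone can be added to Theorem 7.1(1).
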